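\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{conj}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\fB}{\mathfrak B}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Small cap estimates for the moment curve on arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp large value inequality for Weyl sums of every degree on arbitrary subsets of the torus. It yields square root cancellation for a general class of measures, and sharp small cap estimates in which the leading coefficient ranges over a fractal. It also improves Heath-Brown's bounds for exponential sums with smooth phases, for example from the exponent $1/12$ to $5/56$.
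\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of Weyl sums on subsets of their period. Fix $k\ge2$, write $e(t)=e^{2\pi it}$ and $\T=\R/\Z$, and put
\[
P_x(t)=x_1t+\dots+x_kt^k,\qquad f(x)=\sum_{n=1}^Na_ne(P_x(n)),\qquad D=\frac{k(k+1)}2,\qquad q=D+1 .
\]
The guiding question is the extension of Vinogradov's mean value theorem proposed by Wooley \cite[\S8]{Wo}.

\begin{conj}
If $a_n=1$, $p\ge q+1$, and $\fB\subset\T^k$ is measurable, then
\begin{equation}\label{wooley}
\int_{\fB}|f|^p\le C_\e N^\e\big[N^{p/2}|\fB|+N^{p-D}\big].
\end{equation}
\end{conj}

The case $\fB=\T^k$ is the mean value theorem itself \cite{BDG}. The small cap conjecture of Demeter, Guth, and Wang \cite{DGW} is the case of a slab $\T^{k-1}\times[0,N^{-\sigma}]$. Guth and Maldague \cite{GM} proved it for $k=3$, Maldague and Oh \cite{MO} treated thinner cubic slabs, and Jeong and Oh \cite{JO} recently proved it for all $k\ge4$.

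We do not prove \eqref{wooley} for every measurable set. We prove an inequality that holds for every set, and it gives \eqref{wooley} under a purely geometric condition. Here is a first consequence.

\begin{theorem}\label{fractal}
Let $N\ge1$, $A\ge1$, $0\le\theta\le1$, and let $\nu$ be a probability measure on $\T$ with
\[
\nu(B(t,N^{-k}))\le A\,(rN^k)^{-\theta}\,\nu(B(t,r))\qquad\text{for all } t\in\supp\nu,\quad N^{-k}\le r\le1 .
\]
Put $p=k(k-1)+2k\theta$ and assume $p\ge q$, which is automatic for $k\ge4$. If $\sum|a_n|^q\le N$, then
\[
\int_{\T}\int_{\T^{k-1}}|f(x)|^p\,dx_1\cdots dx_{k-1}\,d\nu(x_k)\le C_\e AN^{p/2+\e}.
\]
\end{theorem}

Normalized length on an arc of size $N^{-\sigma}$ satisfies the hypothesis with $\theta=1-\sigma/k$. This gives the exponential sum estimates of \cite{GM,JO}. Every Ahlfors regular measure of dimension $\theta$ also satisfies it, and then the choice $a_n=e(-tn^k)$, $t\in\supp\nu$, shows that $p$ cannot be increased. For cubic slabs the condition $p\ge q$ reads $\sigma\le5/2$, and it is necessary by \cite{MO}.

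To state the general inequality, let $N$ be a power of $2$ and put $I_0=(0,N]$. Let $\cD$ be the set of dyadic subintervals $(r,r+H]$ of $I_0$ with $H\ge1$. Each $I\in\cD$ defines a norm on $\R^k$,
\[
\|x\|_I=|I|\sup_{t\in I}|P_x'(t)|,
\]
and hence a distance on $\T^k$. We call the closed unit ball $B_I(x)\subset\T^k$ an \emph{$I$-plank}. These planks are the wave packets of $f_I=\sum_{n\in I}a_ne(P_x(n))$. Let $\cN_I(E)$ be the least number of $I$-planks that cover $E$.

\begin{theorem}\label{main}
Let $a_n\in\mathbb C$, let $\alpha>0$, and let $E\subset\T^k$ be any set on which $|f|\ge\alpha$. Then
\[
\alpha^q\,\cN_{I_0}(E)\le C_\e N^\e\sum_{\substack{I\in\cD\\ |I|\le N\|a\|_2^2/\alpha^2}}\Big(\frac N{|I|}\Big)^{D}\cN_I(E)\,\|a\|_{\ell^2(I)}^q .
\]
\end{theorem}

\begin{corollary}\label{bounded}
If $\sum|a_n|^q\le N$, $0<\delta\le1$, and $|f|\ge\delta N$ on $E$, then
\[
\cN_{I_0}(E)\le C_\e N^\e\max_{I\in\cD,\ |I|\le\delta^{-2}}\ (\delta^2|I|)^{-q/2}\,\cN_I(E).
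\]
\end{corollary}

So the number of large values in $E$ is controlled by how the phases $P_x$, $x\in E$, look on intervals of length at most $\delta^{-2}$, however long the sum is.

The two ends of the range of $|I|$ are both needed. For random signs $a_n$ we have $|f|\gtrsim N^{1/2}$ on a set of measure $\sim1$. Both sides are then about $N^D$, and only the longest intervals produce this order.

For the other end, divide $I_0$ into $L$ dyadic intervals $J_l$, where $N$ is a large power of $L$. Put $x^{(l)}=(ClL^k/N,0,\dots,0)$ with $C$ large, and $a_n=\epsilon_le(-P_{x^{(l)}}(n))$ on $J_l$, with random signs $\epsilon_l$. The sets $\|x-x^{(l)}\|_{J_l}\le\frac1{100}$ are disjoint, and for some choice of signs $|f|\ge N/2L$ on at least half of their union. Call this subset $E$. Then $\cN_{I_0}(E)\gtrsim L^{D+1}$, while $\cN_I(E)=1$ for $|I|\le4L^2$. Hence $q$, which is the exponent in Drury's restriction theorem \cite{Dr}, cannot be lowered.

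\begin{corollary}\label{general}
Let $p\ge q$, $A\ge1$, and $\sum|a_n|^q\le N$.
\begin{enumerate}
\item If $\cN_I(\fB)\le A|I|^{p/2}(1+N^{D-p/2}|\fB|)$ for all $I\in\cD$, then \eqref{wooley} holds with constant $C_\e A$.
\item Let $\mu$ be any probability measure on $\T^k$ such that
\[
\mu(B_{I_0}(x))\le A\,(|I|/N)^{p/2}\,\mu(B_I(x))\qquad\text{for all } x\in\supp\mu,\quad I\in\cD .
\]
Then $\int|f|^p\,d\mu\le C_\e AN^{p/2+\e}$.
\end{enumerate}
\end{corollary}

The restriction $|I|\le\delta^{-2}$ carries information that the moment estimates lose. We use it to bound individual exponential sums.

\begin{theorem}\label{smooth}
Let $k\ge3$ and $k\le\beta\le k+1-\frac2k$. Let $N\ge1$, and let $F\in C^{k+2}[N,2N]$ be real, with $|F^{(j)}|\sim N^{\beta-j}$ for $j=k+1$ and $j=k+2$. Then, for $N\le N'\le2N$,
\[
\Big|\sum_{N<n\le N'}e(F(n))\Big|\lesssim_\e N^{1-\rho+\e},\qquad \rho=\frac{2k+2-\beta}{(k+1)(k^2+k+2)} .
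\]
\end{theorem}

At $\beta=k$, Heath-Brown's derivative estimate \cite{HB}, which needs the hypothesis only for $j=k+1$, saves $\frac1{k(k+1)}$. Theorem \ref{smooth} saves more for every $k\ge3$. The savings $\frac1{12},\frac1{20},\frac1{30}$ become $\frac5{56},\frac3{55},\frac7{192}$. Small cap estimates are also applied to such sums by Wang \cite{Wa}; we have not been able to compare our exponents with those of that note.

The closest earlier result to Theorem \ref{main} is the amplitude dependent estimate of Jeong and Oh \cite{JO}. It has the same exponent $q$, applies to general functions, and bounds a whole superlevel set by averages of square functions. We treat only exponential sums. The new feature is that an arbitrary set $E$ appears on both sides. Weighted estimates for the parabola are proved in \cite{KK}, periodic Strichartz estimates on fractal sets of times in \cite{Sc}, and estimates for Weyl sums against surface measures in \cite{DL}.

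The proof follows the high/low method and pruning of Guth, Maldague, and Wang \cite{GMW}. From \cite{GM} we take the idea of applying cone decoupling to the high part of a square function. We need a refined decoupling inequality in the sense of \cite{GIOW}, localized to $E$, and we prove it below; see \cite{CLPY} for another weighted formulation. The only deep input is decoupling for the moment curve in $\R^{k-1}$.

We write $X\lesssim Y$ for $X\le CY$, where $C$ depends only on $k$, on any subscripts, and on the fixed exponents and constants in the statement at hand (but not on $A$). We write $X\sim Y$ if $X\lesssim Y\lesssim X$.

We deduce the applications in \S\ref{imps} and sketch the main argument in \S\ref{intuition}. Section \ref{tools} contains the pruning and two counting lemmas. In \S\ref{proof} we combine them in an induction on scales.

\subsection{Consequences of Theorem \ref{main}}\label{imps}

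We use three elementary facts about planks throughout the paper.

\begin{itemize}
\item[(P1)] Let $I=(r,r+H]$. The map $x\mapsto x^r=(P_x^{(j)}(r)/j!)_{1\le j\le k}$ lies in $SL_k(\Z)$ and fixes $x_k$, and $\|x\|_I\sim\max_jH^j|x_j^r|$. So the unit ball has volume $\sim H^{-D}$, and nonzero integer vectors have norm $\gtrsim1$. Also $\cN_I(\T^{k-1}\times\mathfrak a)\lesssim H^{D-k}$ for each arc $\mathfrak a$ of length $\lesssim H^{-k}$.
\item[(P2)] If $I\subset J$, then $\|x\|_I\le\frac{|I|}{|J|}\|x\|_J$. Comparing volumes gives $\cN_J(E)\lesssim(|J|/|I|)^D\cN_I(E)$.
\item[(P3)] A set is \emph{separated} if its points are at mutual distance greater than $1$. An \emph{$I$-net} of $E$ is a maximal subset separated for $\|\cdot\|_I$ on $\T^k$. It has $\sim\cN_I(E)$ points, and the $I$-planks centered at them cover $E$ with bounded overlap.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{bounded}]
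H\"older's inequality gives $\|a\|_2^2\le N$ and $\sum_{|I|=H}\|a\|_{\ell^2(I)}^q\le H^{q/2-1}N$. Insert these in Theorem \ref{main} with $\alpha=\delta N$. There are $O(\log 2N)$ values of $H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{general} and Theorem \ref{fractal}]
Since $p\ge q$, Corollary \ref{bounded} shows that if $|f|\ge\delta N$ on $E$, then
\begin{equation}\label{power}
\cN_I(E)\le M|I|^{p/2}\ \text{ for all }I\in\cD\qquad\Longrightarrow\qquad\cN_{I_0}(E)\lesssim_\e N^\e M\delta^{-p}.
\end{equation}
In each statement the set where $|f|\le N^{1/2}$ is harmless, and $|f|\le N$ everywhere. So we may restrict to $|f|\sim\delta N$ for one dyadic $\delta$. Part (1) now follows from \eqref{power}, since an $I_0$-plank has volume $\lesssim N^{-D}$.

For part (2), the points with $\mu(B_{I_0}(x))\le N^{-D-p}$ have total mass $\lesssim N^{-p}$ by (P3), and we discard them. At the cost of another logarithm, consider the set $E\subset\supp\mu$ on which $|f|\sim\delta N$ and $\mu(B_{I_0}(x))\sim\eta$. The hypothesis and (P3) give $\cN_I(E)\lesssim A\eta^{-1}(|I|/N)^{p/2}$. By \eqref{power},
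\begin{equation}\label{mass}
\mu(E)\lesssim\eta\,\cN_{I_0}(E)\lesssim_\e AN^\e(\delta^2N)^{-p/2},
\end{equation}
as required.

For Theorem \ref{fractal}, we may increase $N$ to a power of $2$, which changes $A$ by a bounded factor. As above, restrict $x_k$ to the set $\Theta\subset\supp\nu$ on which $\nu(B(t,N^{-k}))\sim\eta_0$. By hypothesis, $\Theta$ is covered by $\lesssim A\eta_0^{-1}(H/N)^{k\theta}$ arcs of length $H^{-k}$, for $1\le H\le N$. Put $\eta=\eta_0N^{k-D}$. Then (P1) gives
\[
\cN_I(\T^{k-1}\times\Theta)\lesssim A\eta^{-1}(|I|/N)^{p/2}.
\]
Each $I_0$-plank meets $\T^{k-1}\times\Theta$ in a set of product measure $\lesssim\eta$. So \eqref{mass} holds again.
\end{proof}

The next proof starts, as in Vinogradov's method and \cite{HB}, by replacing $F$ with its Taylor polynomials. We expand along progressions $r+dy$ and average over both $r$ and $d$. Such an average goes back to Mordell's work on complete sums \cite{Mo}.

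\begin{proof}[Proof of Theorem \ref{smooth}]
Assume that $N$ is large. Put
\[
H=N^{2\rho},\qquad R=N^{1-\frac\beta{k+1}}H^{-1},\qquad U=N^{1-\frac\beta{k+2}},\qquad \Delta=H^{-k-1},
\]
and let $M$ be the power of $2$ with $M\le U/R<2M$. The definition of $\rho$ says that $NR=H^D$. The upper bound on $\beta$ says that $\rho\ge\frac1{k(k+1)}$, or equivalently $R\ge1$. We will also use
\begin{equation}\label{numerology}
\Delta U/N\sim M^{-k-1},\qquad M\Delta=o(1),\qquad RU^2/N=o(1).
\end{equation}
The first relation follows from the definitions. In the second, the exponent of $N$ is $\frac\beta{(k+1)(k+2)}-2k\rho\le\frac1{k+2}-\frac2{k+1}<0$. In the third, it is $k(k+1)\rho-\frac{2\beta}{k+2}$. This decreases with $\beta$, and at $\beta=k$ it equals $\frac{k(k+2)}{k^2+k+2}-\frac{2k}{k+2}$, which is negative for $k\ge3$.

\smallskip
\noindent\underline{Step 1: passing to Weyl sums.}
Let $\Sigma$ be the sum in the theorem. Let $\Omega$ be the set of integer pairs $(r,d)$ with $R\le d\le2R$ and $N\le r\le N'-dM$. Then
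\[
|\Sigma|\lesssim U+\frac1{RM}\sum_{(r,d)\in\Omega}\Big|\sum_{y=1}^Me(F(r+dy))\Big| .
\]
Define $x(r,d)=(d^jF^{(j)}(r)/j!)_{1\le j\le k+1}$. The derivative in $y$ of $F(r+dy)-P_{x(r,d)}(y)$ is $O(1/M)$ on $[0,M]$. Sum by parts, and then pigeonhole the length of the partial sum after summing over $\Omega$. We obtain a single $M'\le M$ such that the degree $k+1$ sum $f(x)=\sum_{y\le M'}e(P_x(y))$ satisfies
\begin{equation}\label{taylor}
|\Sigma|\lesssim N^{1-\rho}+\frac1{RM}\sum_{(r,d)\in\Omega}|f(x(r,d))| .
\end{equation}

\smallskip
\noindent\underline{Step 2: spacing.}
Say that $(r,d),(r',d')\in\Omega$ \emph{collide} if their images lie in a common $(0,M]$-plank of $\T^{k+1}$. We claim that there are $\lesssim NR\log N$ collisions.

Put $c(t,d)=d^{k+1}F^{(k+1)}(t)$, so that $|c|\sim\Delta$ and $|\partial_tc|\sim\Delta/N$. In a collision, the $j$th coordinates agree modulo $1$ up to $O(M^{-j})$. Since $\Delta=o(1)$, the case $j=k+1$ gives
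\[
|c(r,d)-c(r',d')|\lesssim M^{-k-1}\sim\Delta U/N .
\]
Fix $d,d'$, and suppose that $(r,r')$ and $(r+u,r'+u')$ both give collisions, with $|u|\le d$. Subtracting the two instances of the last inequality gives $|u'|\lesssim U$. Next subtract the two conditions for $j=k$. By the mean value theorem,
\[
\frac ud\,c_1-\frac{u'}{d'}\,c_2\in\Z+O(M^{-k}),\qquad\text{where }|c_1|\sim|c_2|\sim\Delta,\quad|c_1-c_2|\lesssim M^{-k-1}.
\]
The expression on the left is $O(M\Delta)=o(1)$, so the integer is zero. By \eqref{numerology},
\[
\Big|\frac ud-\frac{u'}{d'}\Big|\lesssim\frac{M^{-k}}\Delta\sim\frac{U^2}{RN}=o(R^{-2}),
\]
which forces $u/d=u'/d'$. Taking $u=0$ shows that $r$ determines $r'$. In general $d/\gcd(d,d')$ divides $u$. So the pair $d,d'$ gives $\lesssim N\gcd(d,d')/R$ collisions, and the claim follows by summing over $d,d'$.

\smallskip
\noindent\underline{Step 3: large values.}
For $N^{-\rho}\le\delta\le1$, let $\Omega_\delta$ be the set of $(r,d)$ with $|f(x(r,d))|\ge\delta M$, and let $E\subset\T^{k+1}$ be its image. The last coordinate is $O(H^{-k-1})$ on $E$. For $|I|\le\delta^{-2}\le H$, fact (P1) in degree $k+1$ therefore gives $\cN_I(E)\lesssim|I|^D$. In degree $k+1$ the exponent of Corollary \ref{bounded} is $\frac{(k+1)(k+2)}2+1$, which is at most $2D$ because $k\ge3$. Hence $\cN_{(0,M]}(E)\lesssim_\e N^\e\delta^{-2D}$. By Step 2 and Cauchy--Schwarz,
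\[
\#\Omega_\delta\lesssim_\e N^\e(NR)^{1/2}\delta^{-D}=N^{1+\e}R\,(\delta N^\rho)^{-D}.
\]
Summing over dyadic $\delta$ in \eqref{taylor} proves the theorem.
\end{proof}

\subsection{The idea of the proof of Theorem \ref{main}}\label{intuition}

This subsection is heuristic. Suppose that $|a_n|=1$ and $|f(x)|\ge\delta N$. The square function $\sum_{|I|=H}|f_I(x)|^2$ equals $N$ when $H=1$, and is at least $\delta^2HN$ in general. So it first rises well above $N$ at a scale $H$ not much larger than $\delta^{-2}$. At that scale it is dominated by its high frequency part $\sum_Ig_I$. The frequencies of the $g_I$ lie near a cone over the moment curve of degree $k-1$.

Assume that every $g_I$ has size about $H$, so that they all add without cancellation at $x$. The square function is roughly constant on \emph{coarse cells}, which are the $N/H$-dilates of $I_0$-planks. We may discard all wave packets of $g_I$ that miss $E$. Decoupling at the exponent $k(k-1)$ then shows that the rest can add coherently on at most about $\max_I\cN_I(E)$ coarse cells. Inside one coarse cell, multilinear restriction allows about $(\delta^2H)^{-k}$ broad large values. The product of the two counts is within the bound of Corollary \ref{bounded}.

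The difficulty is that a few very large $f_I$ could cause the rise. Pruning and refined decoupling deal with this possibility, and they lead to the exponent $q$.

\section{High/low tools for Weyl sums}\label{tools}

Throughout this section $\|a\|_2=1$ and $\alpha>0$. Fix an integer $m>16$, and assume that $N$ is large in terms of $m$ and $k$. Let $L$ be the largest power of $2$ with $L^{(k+1)m^2}\le N$, and put
\[
\Lambda=L^{k+1},\qquad K=\Lambda^m,\qquad H_j=NK^{j-m}\quad(0\le j\le m),\qquad H_*=N/\alpha^2,\qquad\tau=K^5/\alpha .
\]
Then $K^m\le N\lesssim_mK^m$ and $1\le H_0\le K$. Let $\cD_j$ be the set of $I\in\cD$ of length $H_j$. In $K^C$, the exponent $C$ may change from line to line but depends only on $k$.

Let $\gamma(t)=(t,\dots,t^k)$. A function has \emph{bandwidth $b$ about $\xi_0$} for a norm $\|\cdot\|$ if all its frequencies $\xi$ satisfy $|(\xi-\xi_0)\cdot y|\le b\|y\|$ for all $y$. We omit $\xi_0$ when it is $0$. If $I$ has left endpoint $r$, then $f_I$ has bandwidth $1$ about $\gamma(r)$ for $\|\cdot\|_I$. A Schwartz function \emph{adapted} to a norm is a multiple of a fixed Schwartz function, in linear coordinates in which the norm is comparable to the Euclidean one. All convolutions are over $\R^k$.

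\subsection{Truncated square functions and pruning}

Let $\omega_I(y)=c|I|^D(1+\|y\|_I)^{-q}$, with $c$ chosen so that $\int\omega_I=1$. If $g$ has bandwidth $O(1)$ about some point for $\|\cdot\|_I$, then a smooth reproducing kernel gives the locally constant property
\begin{equation}\label{lc}
|g|\lesssim|g|*\omega_I .
\end{equation}
Let $\varphi(t)=t^2/(1+t/\tau)$ for $t\ge0$. This function is increasing and convex. It satisfies $\varphi(2t)\le4\varphi(t)$ and $\frac12\min(t^2,\tau t)\le\varphi(t)\le\min(t^2,\tau t)$. Define
\[
\Phi_I=\varphi(|f_I|)*\omega_I,\qquad S_j=\sum_{I\in\cD_j}\Phi_I .
\]

\begin{lemma}\label{phi}
For all $I'\subset I$ in $\cD$ and all $x,y$,
\[
\varphi(|f_I|)\lesssim\Phi_I,\qquad\Phi_I(x+y)\le(1+\|y\|_I)^q\,\Phi_I(x),\qquad\Phi_{I'}*\omega_I\lesssim\Phi_{I'} .
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{lc} and Jensen's inequality. The second holds for $\omega_I$, and hence for $\Phi_I$. For the third, we show that $\int\omega_{I'}(x-y)\omega_I(y)\,dy\lesssim\omega_{I'}(x)$. This is clear if $\|x\|_{I'}\le2$, so assume otherwise. Where $\|y\|_{I'}\le\frac12\|x\|_{I'}$, we have $\omega_{I'}(x-y)\lesssim\omega_{I'}(x)$. Elsewhere, (P2) and $q\ge D$ give
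\[
\omega_I(y)\lesssim|I|^D\big(\tfrac{|I|}{|I'|}\|x\|_{I'}\big)^{-q}\lesssim\omega_{I'}(x).
\]
In each region the other factor has integral at most $1$.
\end{proof}

Let $\phi_I\ge0$ be adapted to $\|\cdot\|_I$, with integral $1$ and bandwidth $1$. The pruned version of $f_I$ is
\[
u_I=\chi_If_I,\qquad\text{where }\chi_I=1_{\{\Phi_I\le\tau^2\}}*\phi_I .
\]
It is a trigonometric polynomial of bandwidth $2$ about $\gamma(r)$ for $\|\cdot\|_I$, where $r$ is the left endpoint of $I$.

\begin{lemma}[Pruning]\label{prune}
We have $|u_I|^2\lesssim\min(\Phi_I,\tau^2)$ and $\tau|f_I-u_I|\lesssim\Phi_I$.
\end{lemma}

\begin{proof}
We may assume $f_I\not\equiv0$, so that $\Phi_I>0$. Fix $x$ and put $s=\Phi_I(x)/\tau^2$. We have $0\le\chi_I\le1$, and the second claim of Lemma \ref{phi} gives
\[
1-\chi_I(x)\le\tau^{-2}\,\Phi_I*\phi_I(x)\lesssim s,\qquad\chi_I(x)\le\tau^2\,\Phi_I^{-1}*\phi_I(x)\lesssim s^{-1}.
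\]
By the first claim, $|f_I(x)|\lesssim\tau s^{1/2}$ if $s\le1$, and $|f_I(x)|\lesssim\tau s$ if $s\ge1$. Both conclusions follow in either case.
\end{proof}

In particular,
\begin{equation}\label{error}
S_j(x)\le K^2\qquad\Longrightarrow\qquad\sum_{I\in\cD_j}|f_I(x)-u_I(x)|\lesssim K^{-3}\alpha .
\end{equation}

\subsection{The first high scale}

For $I\in\cD_j$ with $j\ge1$, let $I^1,\dots,I^K\in\cD_{j-1}$ be its subintervals, from left to right. Call a pair $(i,i')$ \emph{distant} if $|i-i'|\ge4L^k$, and put
\[
g_I^{i,i'}=\big(u_{I^i}\overline{u_{I^{i'}}}\big)*\omega_I .
\]

\begin{lemma}[High dominance]\label{high}
Suppose that $K^4H_*<N$ and $|f(x)|\ge\alpha$. Then there are $1\le j\le m$ and a distant pair $(i,i')$ such that
\begin{equation}\label{highset}
H_j\le K^4H_*,\qquad S_{j-1}(x)\le K^2,\qquad\Big|\sum_{I\in\cD_j}g_I^{i,i'}(x)\Big|\ge K^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
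If $S_l(x)\le K^2$, then \eqref{error}, Lemma \ref{prune}, and Cauchy--Schwarz give
\[
\alpha/2\le\sum_{I\in\cD_l}|u_I(x)|\lesssim K(N/H_l)^{1/2},
\]
so $H_l\le K^3H_*$. Since $H_m=N$, it follows that $S_m(x)>K^2=\Lambda^mK$. On the other hand, $S_0\le H_0\|a\|_2^2\le K$. Let $j\ge1$ be the least index with $S_j(x)>\Lambda^jK$. The first two inequalities in \eqref{highset} then hold.

For $I\in\cD_j$, the properties of $\varphi$ give
\[
\varphi(|f_I|)\le2\Big|\sum_iu_{I^i}\Big|^2+2\tau\sum_i|f_{I^i}-u_{I^i}| .
\]
Expand the square. By Lemma \ref{prune}, the last sum and the pairs that are not distant contribute $\lesssim L^k\sum_i\Phi_{I^i}$. Convolve with $\omega_I$, apply Lemma \ref{phi}, and sum over $I$:
\[
S_j\le CL^kS_{j-1}+2\sum_{(i,i')\text{ distant}}\Big|\sum_{I\in\cD_j}g_I^{i,i'}\Big| .
\]
At $x$ we have $S_j>L^{k+1}S_{j-1}$, so the first term on the right is at most $S_j/2$. Since $S_j(x)>4$ and there are at most $K^2$ pairs, the third inequality follows.
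\end{proof}

\subsection{Refined decoupling for the high part}

For the rest of this section, fix $1\le j\le m$ and a distant pair $(i,i')$. Write $H=H_j$ and $g_I=g_I^{i,i'}$. For $J\in\cD$ with $|J|\ge H$, define
\[
|y|_J=H\sup_J|P_y'|,\qquad g_J=\sum_{I\in\cD_j,\ I\subset J}g_I .
\]
These norms increase with $J$, and $|\cdot|_I=\|\cdot\|_I$ for $I\in\cD_j$. The unit balls of $|\cdot|_{I_0}$ are the coarse cells of \S\ref{intuition}. In $\R^k$ they have volume $\sim(N/H)^kN^{-D}$.

We use the decoupling theorem of Bourgain, Demeter, and Guth \cite{BDG} in the following form; see \cite[Theorem 1.2 and Lemma 3.6]{GLYZ}.

\begin{theorem}\label{bdg}
Let $n\ge1$ and $p=n(n+1)$, and divide $[0,1]$ into $L$ equal intervals $\vartheta$. Suppose that each $F_\vartheta$ is a Schwartz function on $\R^n$, with Fourier support within $O(L^{-n})$ of the convex hull of $\{(t,\dots,t^n):t\in\vartheta\}$. Then
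\[
\Big\|\sum_\vartheta F_\vartheta\Big\|_p\lesssim_\e L^\e\Big(\sum_\vartheta\|F_\vartheta\|_p^2\Big)^{1/2}.
\]
\end{theorem}

The passage from the curve to the cone in small steps, used in the next proof, is in the manner of Pramanik and Seeger \cite{PS}.

\begin{lemma}[Counting coarse cells]\label{coarse}
Let $E\subset\T^k$, and let $Z_I$ be an $I$-net of $E$ for each $I\in\cD_j$. Let $Y\subset E$ be separated for $|\cdot|_{I_0}$ on $\T^k$, and suppose that $|g_{I_0}|\ge K^{-2}$ and $S_{j-1}\le K^2$ on $Y$. Then
\[
\#Y\lesssim_mK^C\Big(\frac NH\Big)^{D-k}\tau^{q-2k}\sum_{I\in\cD_j}\sum_{l=1}^K\ \sup_y\sum_{z\in Z_I}|f_{I^l}(z+y)|^q .
\]
\end{lemma}

\begin{proof}
We may assume $Y\neq\emptyset$. Put $p=k(k-1)$, so that $p/2=D-k$, and let $b_I=\sum_l\min(\Phi_{I^l},\tau^2)$. Lemmas \ref{phi} and \ref{prune} give
\[
|g_I|\lesssim b_I,\qquad b_I(x+y)\le(1+\|y\|_I)^q\,b_I(x).
\]
We introduce weights that vary more slowly:
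\[
w_I(x)=\sup_y\frac{b_I(x+y)}{(1+\|y\|_I/K)^q},\qquad w_J=\sum_{I\in\cD_j,\ I\subset J}w_I,\qquad V_J(x)=\big(1+\operatorname{dist}_J(x,E)/K\big)^{-B}.
\]
Here $\operatorname{dist}_J$ is the distance on $\T^k$ induced by $|\cdot|_J$, and $B=q(\frac p2+1)+k+1$. We have $b_I\le w_I\le K^qb_I$, and $V_J\le V_{J'}$ for $J'\subset J$. Moreover,
\begin{equation}\label{slow}
w_J(x+y)\le(1+|y|_J/K)^q\,w_J(x),\qquad V_J(x+y)\le(1+|y|_J/K)^B\,V_J(x).
\end{equation}
If $w_J$ vanishes somewhere, then $w_J$ and $g_J$ vanish identically, and we omit $J$ from all sums. Define
\[
\cE_J=\int_{\T^k}|g_J|^p\,w_J^{1-p/2}\,V_J .
\]

\smallskip
\noindent\underline{Step 1: one decoupling step.}
Let $|J|\ge LH$, and let $J'$ run over the $L$ dyadic subintervals of $J$ of length $|J|/L$. We claim that
\begin{equation}\label{onestep}
\cE_J\lesssim_mL^{1/m}\sum_{J'}\cE_{J'} .
\end{equation}

Put $h=(i-i')H/K$, so that $4L^kH/K\le|h|\le H$. Let $r$ be the left endpoint of $I^{i'}$. By the bandwidths of $u_{I^i}$ and $u_{I^{i'}}$, each frequency $\xi$ of $g_I$ satisfies
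\begin{equation}\label{freq}
\Big|\xi\cdot y-\int_r^{r+h}P_y'\Big|\le\frac{4H}K\sup_I|P_y'|\le L^{-k}|h|\sup_I|P_y'|\qquad\text{for all }y .
\end{equation}
Let $\phi$ be adapted to the norm $|\cdot|_J/K$, with bandwidth $1$ for this norm and $\int|\phi|^p=1$. Its frequencies satisfy $|\xi\cdot y|\le L^{-k}|h|\sup_J|P_y'|$.

Let $t\mapsto v(t)$ be the increasing affine map of $J$ onto $(0,1]$. Introduce linear coordinates $\zeta_0,\dots,\zeta_{k-1}$ for $y$ by
\[
hP_y'(t)=\sum_{s=0}^{k-1}\zeta_s\,v(t)^s .
\]
Fix $x$, and consider $G_{J'}(y)=g_{J'}(x+y)\phi(y)$. By \eqref{freq}, each frequency of $G_{J'}$ in these coordinates is within $O(L^{-k})$ of an average of $(1,v,\dots,v^{k-1})$ over a subinterval of $v(J')$. So for each fixed $\zeta_0$, Theorem \ref{bdg} with $n=k-1$ applies in the other variables. Integrate in $\zeta_0$ using Minkowski's inequality, and then apply H\"older's inequality with the weights $w_{J'}(x)$:
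\[
\int|g_J(x+y)\phi(y)|^p\,dy\lesssim_mL^{1/m}\Big(\sum_{J'}\|G_{J'}\|_p^2\Big)^{p/2}\le L^{1/m}w_J(x)^{\frac p2-1}\sum_{J'}w_{J'}(x)^{1-\frac p2}\|G_{J'}\|_p^p .
\]
Multiply by $w_J(x)^{1-p/2}V_J(x)$, use $V_J\le V_{J'}$, and integrate over $x\in\T^k$. By \eqref{slow}, convolution with $|\phi|^p$ changes each of $w_J^{1-p/2}V_J$ and $w_{J'}^{1-p/2}V_{J'}$ by a factor $\sim1$. This proves \eqref{onestep}.

The ratio $N/H$ is a power of $L$ with exponent at most $(k+1)m^2$, and $(N/H)^{1/m}\le K$. Iterating \eqref{onestep} therefore gives
\begin{equation}\label{iterated}
\cE_{I_0}\lesssim_mK\sum_{I\in\cD_j}\cE_I .
\end{equation}

\smallskip
\noindent\underline{Step 2: the left side of \eqref{iterated}.}
Let $z\in Y$. Then $w_{I_0}(z)\le K^qS_{j-1}(z)\le K^{q+2}$, so
\[
|g_{I_0}(z+y)|\lesssim w_{I_0}(z+y)\le K^{q+2}(1+|y|_{I_0})^q .
\]
By \eqref{freq}, $g_{I_0}$ has bandwidth $2$ for $|\cdot|_{I_0}$. Differentiating a reproducing kernel gives $|g_{I_0}(z+y)-g_{I_0}(z)|\lesssim K^{q+2}|y|_{I_0}$ for $|y|_{I_0}\le1$. Hence, on the ball of radius $K^{-q-5}$ about $z$, we have $|g_{I_0}|\ge\frac12K^{-2}$, $w_{I_0}\lesssim K^{q+2}$, and $V_{I_0}\gtrsim1$. These balls embed in $\T^k$ by (P1), and they are disjoint. Therefore
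\[
\cE_{I_0}\gtrsim K^{-C}(N/H)^kN^{-D}\,\#Y .
\]

\smallskip
\noindent\underline{Step 3: the right side of \eqref{iterated}.}
Every $x\in\T^k$ can be written as $z+y$ with $z\in Z_I$ and $\|y\|_I\le\operatorname{dist}_I(x,E)+1$. By \eqref{slow} and the choice of $B$,
\[
\cE_I\lesssim\int_{\T^k}w_I^{\frac p2+1}V_I\lesssim K^C\sum_{z\in Z_I}b_I(z)^{\frac p2+1}\int_{\R^k}\frac{dy}{(1+\|y\|_I/K)^{k+1}}\lesssim K^CH^{-D}\sum_{z\in Z_I}b_I(z)^{\frac p2+1}.
\]
Now $p+2=2q-2k$ and $q\ge2k$. So Jensen's inequality gives
\[
\min(\Phi_{I^l},\tau^2)^{\frac p2+1}\le\tau^{q-2k}\,\Phi_{I^l}^{q/2}\le\tau^{q-2k}\,|f_{I^l}|^q*\omega_{I^l}.
\]
Sum over $z$ and $l$, and combine with \eqref{iterated} and Step 2.
\end{proof}

\subsection{Local multilinear restriction}

The next lemma is a discrete form of the standard $L^{2k}$ estimate for the moment curve. Its trilinear case is used in \cite{GM}.

\begin{lemma}[Counting inside a coarse cell]\label{multi}
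Let $J_1,\dots,J_k\in\cD_{m-1}$ be at mutual distance at least $N/K$, and put $U_l=\sum_{I\in\cD_{j-1},\,I\subset J_l}u_I$. Let $z\in\R^k$, and let $X\subset\{x\in\R^k:|x-z|_{I_0}\le1\}$ be separated for $\|\cdot\|_{I_0}$. Then
\[
\sum_{x\in X}\prod_{l=1}^k|U_l(x)|^2\lesssim K^C(N/H)^k\,S_{j-1}(z)^k .
\]
\end{lemma}

\begin{proof}
Let $\phi$ be adapted to $|\cdot|_{I_0}$, with bandwidth $1$ and with $|\phi|\sim1$ on the unit ball. The function $G(y)=\phi(y)\prod_lU_l(z+y)$ has bandwidth $O(1)$ for $\|\cdot\|_{I_0}$. By \eqref{lc} and the separation of $X$, the sum in the lemma is $\lesssim N^D\int|G|^2$.

Expand $G$ over $k$-tuples of intervals in $\cD_{j-1}$, one inside each $J_l$, with left endpoints $r_1,\dots,r_k$. Each term has bandwidth $O(1)$ about $\sum_l\gamma(r_l)$ for $|\cdot|_{I_0}$. Suppose that the Fourier supports of two terms meet. Testing with $P_y(t)=(t/N)^s$ gives
\[
\Big|\sum_l(r_l/N)^s-\sum_l(r_l'/N)^s\Big|\lesssim H/N\qquad(1\le s\le k).
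\]
By Newton's identities, the polynomials $\prod_l(t-r_l/N)$ and $\prod_l(t-r_l'/N)$ differ by $O(H/N)$ on $[0,1]$. Evaluating at $t=r_l/N$ and using the separation of the $J_l$ gives $|r_l-r_l'|\lesssim K^{k-1}H$. So each Fourier support meets $\lesssim K^{k^2}$ others. By Plancherel's theorem and Lemmas \ref{phi} and \ref{prune},
\[
\int|G|^2\lesssim K^{k^2}\int|\phi(y)|^2S_{j-1}(z+y)^k\,dy\lesssim K^{k^2}S_{j-1}(z)^k\,(N/H)^kN^{-D}.\qedhere
\]
\end{proof}

\section{The induction on scales}\label{proof}

Call $\kappa>0$ \emph{admissible} if Theorem \ref{main} holds with $C_\kappa N^\kappa$ in place of $C_\e N^\e$, for all $N$, $a$, $\alpha$, and $E$. The change of variables in (P1) then gives the same statement with any interval of $\cD$ in place of $I_0$. We must show that the infimum of the admissible exponents is $0$.

Normalize $\|a\|_2=1$, so that the sum in Theorem \ref{main} runs over $|I|\le H_*=N/\alpha^2$. We may assume that $E$ is not empty, and then $H_*\ge1$ by Cauchy--Schwarz. For dyadic $1\le H\le N$, put
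\[
W(H)=\Big(\frac NH\Big)^D\sum_{|I|=H}\cN_I(E)\,\|a\|_{\ell^2(I)}^q,\qquad\cW=\sum_{H\le H_*}W(H).
\]
By (P2) and H\"older's inequality, $W(H)\lesssim(H/H')^{q/2}W(H')$ for $H'\le H$. Hence
\begin{equation}\label{W}
W(H)\lesssim(1+H/H_*)^{q/2}\,\cW
\end{equation}
for all $H$. In particular,
\begin{equation}\label{trivial}
\alpha^q\cN_{I_0}(E)=(N/H_*)^{q/2}W(N)\lesssim(1+N/H_*)^q\,\cW ,
\end{equation}
so $q$ is admissible.

Now fix an admissible $\kappa\le q$, and adopt the notation of \S\ref{tools}. Implicit constants may depend on $m$ and $\kappa$ from here on. Assume for now that
\begin{equation}\label{range}
H_*\le N^{1-1/\sqrt m}.
\end{equation}
Since $m>16$, this implies $K^4H_*<N$, so Lemma \ref{high} applies at every point of $E$.

\subsection{The broad part of $E$}

Let $E_{\rm br}$ be the set of $x\in E$ for which there are $J_1,\dots,J_k\in\cD_{m-1}$, at mutual distance at least $N/K$, with $|f_{J_l}(x)|\ge\alpha/(2K)$ for every $l$.

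\begin{proposition}\label{broad}
We have $\alpha^q\cN_{I_0}(E_{\rm br})\lesssim K^CN^{\kappa(1-1/\sqrt m)}\,\cW$.
\end{proposition}

\begin{proof}
Divide $E_{\rm br}$ into at most $mK^{k+2}$ sets, according to $J_1,\dots,J_k$ and the indices $j,i,i'$ given by Lemma \ref{high}. Let $E'$ be one of these sets, assumed nonempty, and put $H=H_j\le K^4H_*$. Let $Y$ be a maximal subset of $E'$ separated for $|\cdot|_{I_0}$.

By \eqref{error} at level $j-1$, the functions of Lemma \ref{multi} satisfy $|U_l|\ge\alpha/(4K)$ on $E'$. Each point of an $I_0$-net of $E'$ is within $|\cdot|_{I_0}$-distance $1$ of some $z\in Y$, and $S_{j-1}(z)\le K^2$. Lift the points near each $z$ to $\R^k$ and apply Lemma \ref{multi}. This gives
\[
\cN_{I_0}(E')\lesssim K^C(N/H)^k\alpha^{-2k}\,\#Y .
\]
By \eqref{highset}, Lemma \ref{coarse} applies to $Y$. Since $\alpha\tau=K^5$, we obtain
\begin{equation}\label{recursion}
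\alpha^q\cN_{I_0}(E')\lesssim K^C\Big(\frac NH\Big)^D\sum_{I\in\cD_j}\sum_{l=1}^K\ \sup_y\sum_{z\in Z_I}|f_{I^l}(z+y)|^q .
\end{equation}

For fixed $y$, the function $z\mapsto f_{I^l}(z+y)$ is a Weyl sum over $I$ whose coefficients have modulus at most $|a_n|$. Its values above $\|a\|_{\ell^2(I)}$ fall into $O(\log 2H)$ dyadic ranges. For each range, apply the admissibility of $\kappa$, on the interval $I$, to the corresponding subset of $Z_I$. The result is
\[
\sum_{z\in Z_I}|f_{I^l}(z+y)|^q\lesssim H^\kappa\log(2H)\sum_{I'\in\cD,\ I'\subset I}\Big(\frac H{|I'|}\Big)^D\cN_{I'}(E)\,\|a\|_{\ell^2(I')}^q ,
\]
where the term $I'=I$ accounts for the smaller values. Insert this in \eqref{recursion}, and use $\log N\lesssim K$, \eqref{W}, and $H\le K^4H_*$:
\[
\alpha^q\cN_{I_0}(E')\lesssim K^CH^\kappa\sum_{H'\le H}W(H')\lesssim K^CH_*^\kappa\,\cW .
\]
The proposition now follows from \eqref{range}.
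\end{proof}

\subsection{Multilinear reduction}

The remaining points are handled by the broad/narrow argument of Bourgain and Guth \cite{BG}.

\begin{proposition}\label{narrow}
We have $\alpha^q\cN_{I_0}(E\setminus E_{\rm br})\lesssim(N/K)^\kappa\,\cW$.
\end{proposition}

\begin{proof}
Let $x\in E\setminus E_{\rm br}$. Fewer than $2k$ intervals $J\in\cD_{m-1}$ have $|f_J(x)|\ge\alpha/(2K)$, since otherwise we could choose $k$ of them with no two adjacent. The other intervals contribute at most $\alpha/2$ to $|f(x)|$. So $x$ lies in one of the sets
\[
E_J=\{x\in E:|f_J(x)|\ge\alpha/(4k)\}.
\]
Use (P2), and then the admissibility of $\kappa$ on $J$. The intervals that occur have length at most $(N/K)(4k/\alpha)^2\le H_*$. Thus
\[
\alpha^q\cN_{I_0}(E_J)\lesssim K^D\alpha^q\cN_J(E_J)\lesssim\Big(\frac NK\Big)^\kappa\sum_{I\subset J,\ |I|\le H_*}\Big(\frac N{|I|}\Big)^D\cN_I(E)\,\|a\|_{\ell^2(I)}^q .
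\]
Sum over $J$.
\end{proof}

\subsection{Proof that Propositions \ref{broad} and \ref{narrow} imply Theorem \ref{main}}

If \eqref{range} fails, or if $N$ is bounded in terms of $m$, use \eqref{trivial}. Otherwise use the two propositions and $K\sim_mN^{1/m}$. We conclude that if $\kappa\le q$ is admissible, then so is
\[
\Psi_m(\kappa)=\max\Big\{\frac q{\sqrt m},\ \ \kappa\Big(1-\frac1m\Big),\ \ \kappa\Big(1-\frac1{\sqrt m}\Big)+\frac Cm\Big\}
\]
for every $m>16$, where $C$ depends only on $k$.

Let $\kappa_0$ be the infimum of the admissible exponents, and suppose that $\kappa_0>0$. For large $m$ we have $\Psi_m(\kappa_0)<\kappa_0$. By continuity, $\Psi_m(\kappa)<\kappa_0$ for some admissible $\kappa\le q$, which is a contradiction. Hence $\kappa_0=0$, and Theorem \ref{main} is proved.\qed

\begin{thebibliography}{GLYZ}

\bibitem[BDG]{BDG} J. Bourgain, C. Demeter, and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.

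\bibitem[BG]{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem[CLPY]{CLPY} A. Carbery, Z. K. Li, Y. Pang, and P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, arXiv:2510.04345.

\bibitem[DGW]{DGW} C. Demeter, L. Guth, and H. Wang, \emph{Small cap decouplings}, Geom. Funct. Anal. 30 (2020), 989--1062.

\bibitem[DL]{DL} C. Demeter and B. Langowski, \emph{Restriction of exponential sums to hypersurfaces}, Int. Math. Res. Not. (2023).

\bibitem[Dr]{Dr} S. W. Drury, \emph{Restrictions of Fourier transforms to curves}, Ann. Inst. Fourier 35 (1985), 117--123.

\bibitem[GLYZ]{GLYZ} S. Guo, Z. K. Li, P.-L. Yung, and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021); arXiv:1912.09798.

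\bibitem[GIOW]{GIOW} L. Guth, A. Iosevich, Y. Ou, and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem[GM]{GM} L. Guth and D. Maldague, \emph{Small cap decoupling for the moment curve in $\R^3$}, arXiv:2206.01574.

\bibitem[GMW]{GMW} L. Guth, D. Maldague, and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024), 875--917.

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{A new $k$th derivative estimate for exponential sums via Vinogradov's mean value}, Proc. Steklov Inst. Math. 296 (2017), 88--103.

\bibitem[JO]{JO} S. Jeong and C. Oh, \emph{Amplitude dependent wave envelope type estimates for moment curves and applications}, arXiv:2611.26581.

\bibitem[KK]{KK} J. Kim and H. Ko, \emph{Weighted wave envelope estimates for the parabola}, arXiv:2511.04503.

\bibitem[MO]{MO} D. Maldague and C. Oh, \emph{On the small cap decoupling for the moment curve in $\R^3$}; see the statement in \cite[\S1.1]{JO}.

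\bibitem[Mo]{Mo} L. J. Mordell, \emph{On a sum analogous to a Gauss's sum}, Quart. J. Math. 3 (1932), 161--167.

\bibitem[PS]{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007), 61--103.

\bibitem[Sc]{Sc} R. Schippa, \emph{Weighted decoupling inequalities via fractal bilinear Kakeya estimates}, arXiv:2610.32655.

\bibitem[Wa]{Wa} X. Wang, \emph{A technical note on exponential sums and small cap decoupling}, arXiv:2611.41762.

\bibitem[Wo]{Wo} T. D. Wooley, \emph{Subconvexity in inhomogeneous Vinogradov systems}, arXiv:2202.14003.

\end{thebibliography}

\end{document}
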